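\documentclass[leqno,oneside]{article}
\usepackage[left=3.2cm,right=3.2cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\Res{\mathcal R}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\Hdiv{H(\mathrm{div})}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Wave breaking at positive depth for the two-dimensional Green--Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that smooth finite-energy solutions of the two-dimensional Green--Naghdi equations over a flat bottom can break in finite time.
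The fluid starts from rest and is driven by gravity alone.
Up to the singular time the depth stays arbitrarily close to a positive constant and the velocity stays arbitrarily small, while the slope of the free surface and the curl of the velocity become unbounded.
The singularity is produced by a cascade of Rayleigh--Taylor instabilities in the horizontal plane, in which the depth acts as a density.
\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{2020 \textit{Mathematics Subject Classification}: 35B44, 35Q35, 76B15, 76E30.}}

\section{Introduction}

The Green--Naghdi equations~\cite{GN,Serre} describe long gravity waves of arbitrary amplitude.
They add to the shallow water equations the pressure caused by vertical acceleration.
Solutions of the shallow water equations may break, that is, remain bounded while their slope becomes infinite~\cite{Whitham}.
The additional pressure opposes the compression behind this phenomenon, and one may ask whether it prevents breaking altogether.
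We show that in two horizontal dimensions it does not.
There is a smooth initial surface of arbitrarily small amplitude and energy which, released from rest, develops an infinite slope in finite time without ever approaching the bottom.
The precise statement is Theorem~\ref{thm:main}.
\medskip

For positive depth the two-dimensional Cauchy problem is locally well-posed~\cite{AL,DI}.
The question of global regularity is discussed in~\cite{DK}, where it is studied numerically in one dimension.
The singularities found in the literature concern different situations.
In~\cite{BG} the surface touches the bottom already at the initial time.
Blow-up of derivatives is known for a non-dispersive regularization of the shallow water equations~\cite{LPP} and for modified Green--Naghdi systems, including the one with surface tension~\cite{Gue}.
For the Green--Naghdi equations themselves we know of no earlier example of breaking at positive depth.

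Our proof belongs to the family of cascade constructions developed for incompressible fluids by C\'ordoba, Mart\'inez-Zoroa and their collaborators~\cite{CM,CLM1,CLM2}.
For the forced Boussinesq equations, \cite{CLM1,AB} amplify an oscillation by an unstable stratification and then bring its vorticity back to zero, so that a steeper stratification remains.
The force was removed for the three-dimensional Euler equations in~\cite{OAI}, see also~\cite{ABC,Zheng}.
We take two ideas from that work.
Corrections are obtained from a boundary value problem in time, whose coercivity needs only an upper bound on the pressure Hessian, and this bound is preserved by using strongly skewed wave profiles.
The results closest to ours are those on unforced blow-up for the Boussinesq equations, due to Chen, Hou and Xiang and to Shao, Wei and Zhang (see the account in~\cite[\S1]{SWZ}), for axisymmetric Euler flows~\cite{SWZ}, and for the inhomogeneous Euler equations~\cite{Inh}.
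Lagrangian amplitude equations of the type~\eqref{eq:ident} below, and corrections that keep the initial velocity fixed, appear in~\cite{SWZ}.

These theorems do not apply to the Green--Naghdi equations, and we use none of them.
The flow is compressible, the depth obeys a second order equation along each trajectory, and the role of gravity in the instability is played by the unknown horizontal pressure gradient.
To handle this we regard horizontal position and depth as one unknown subject to a constraint, with the pressure as multiplier.
The linearized problem is then posed on a space of admissible functions, whose orthogonal complement consists of pressure forces as in~\cite{NPT}.
Two further choices keep the proof short.
We work with analytic approximate solutions, so that the equations are solved exactly only in the limit.
Moreover, each step of the cascade uses three waves whose interaction reduces to an explicitly solvable Riccati equation.
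\medskip

The article is organized as follows.
In \S\ref{sec:lag} we introduce the Lagrangian formulation and a class of approximate solutions.
The linearized equations are solved in \S\ref{sec:slow} for slowly varying perturbations and in \S\ref{sec:osc} for oscillating ones.
In \S\ref{sec:packet} we add one localized wave to an approximate solution.
In \S\ref{sec:layers} we combine three such waves to turn an unstable layer into a much steeper one.
The main theorem is stated and proved in \S\ref{sec:main}.

\section{Lagrangian formulation}\label{sec:lag}

This section sets up the equations and the notation.
For $a,b\in\R^2$ we write $a^\perp=(-a_2,a_1)$, $a\times b=a^\perp\cdot b$ and $a\otimes b=ab^\top$.
For a $2\times2$ matrix $F$, the cofactor matrix $\cof F$ and $\adj F=(\cof F)^\top$ are linear in $F$, and $(\cof F)n^\perp=(Fn)^\perp$.
Dot products of complex vectors are bilinear.

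\subsection{The Green--Naghdi equations}

We scale gravity and the depth at infinity to one.
With $D_t=\partial_t+u\cdot\nabla$, the depth $h>0$, the horizontal velocity $u\in\R^2$ and the vertically integrated pressure $p$ satisfy on $\R^2$
\begin{equation}\label{eq:GN}
D_th+h\nabla\cdot u=0,\qquad hD_tu+\nabla p=0,\qquad p=\frac{h^2}2+\frac{h^2}3D_t^2h .
\end{equation}
Eliminating the time derivatives shows that $p$ is determined by $(h,u)$ through
\begin{equation}\label{eq:ell}
-\nabla\cdot\Big(\frac{\nabla p}h\Big)+\frac{3p}{h^3}=\frac3{2h}+(\nabla\cdot u)^2+\tr\big((\nabla u)^2\big).
\end{equation}
We use the following result~\cite[Theorem~1]{DI}.
Let $N\ge4$ be an integer and $\mathbb X^N=\{u\in H^N\colon\nabla\cdot u\in H^N\}$.
If $(h_0-1,u_0)\in H^N\times\mathbb X^N$ and $\inf h_0>0$, then for some $T>0$ the system~\eqref{eq:GN} has a unique solution $(h-1,u)\in C([0,T];H^N\times \mathbb X^N)$ with these data, and its depth is bounded away from zero.

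As in~\cite{MS} we describe the flow by the positions $X(t,y)$ of the fluid columns.
The labels $y$ are chosen so that $\mathrm dy$ is the mass measure, and $h,p$ are from now on functions of $(t,y)$.
With $F=\nabla X$, the equations say that the residuals
\begin{equation}\label{eq:res}
R_1\coloneqq X_{tt}+(\cof F)\nabla p,\qquad
R_2\coloneqq \frac{h_{tt}}3+\frac12-\frac p{h^2},\qquad
R_3\coloneqq\det F-\frac1h
\end{equation}
vanish.
Whether or not they vanish, we set
\[
\tau\coloneqq 1/h,\qquad d\coloneqq F^{-\top}\nabla h,\qquad a\coloneqq F^{-\top}\nabla p,\qquad H\coloneqq(\nabla a)F^{-1},\qquad M\coloneqq F_tF^{-1}.
\]
Thus $d$, $a$ and $M$ are the Eulerian gradients of depth, pressure and velocity.
The matrix $H$ is the Eulerian Hessian of the pressure, and in particular it is symmetric.

\subsection{Approximate solutions}

For $f$ holomorphic on $\Sigma_\rho=\{y\in\C^2\colon|\im y|<\rho\}$ let
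\[
\|f\|_\rho\coloneqq\sup_{\Sigma_\rho}|f|+\sup_{y'\in\R^2,\,|y'|<\rho}\|f(\cdot+\mathrm iy')\|_{L^2(\R^2)} .
\]
For $C^j$ functions of $t\in[-T,T]$ with values in this space, let $\|f\|_{j,\rho}\coloneqq\sum_{i\le j}\sup_t\|\partial_t^if\|_\rho$.
The positive part of the largest eigenvalue of $H$ is denoted by $\Lambda_+(H)$.
We fix a number $a_*>0$, to be chosen in \S\ref{sec:main}.

\begin{defi}[States]\label{def:state}
Let $0<T\le1/10$.
A real-valued triple $S=(X,h,p)$ on $[-T,T]\times\R^2$, even in $t$, is a \emph{$K$-state} if
\begin{enumerate}[label=\roman*)]
\item $\|X-y\|_{3,1/K}+\|h-1\|_{3,1/K}+\|p-\frac12\|_{1,1/K}\le K$;
\item $\Res(S)\coloneqq\|R_1\|_{1,1/K}+\|R_2\|_{1,1/K}+\|R_3\|_{3,1/K}\le\frac16$;
\item for all $t$ one has $|a(t,0)|\ge a_*+K^{-1/2}$ and
\[
\sup_{\Sigma_{1/K}}|h-1|+\sup_{\R^2}\big(|p-\tfrac12|+|a|+\Lambda_+(H)\big)\le\tfrac12-K^{-1/2}.
\]
\end{enumerate}
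\end{defi}

Evenness encodes that the fluid is at rest at $t=0$.
The definition is preserved when $K$ is increased or $T$ is decreased.
Throughout, $K$ exceeds a threshold that depends only on $a_*$, and generic constants $c,C>0$ may depend on $a_*$.
We write
\[
A\lesssim B\quad\text{if}\quad A\le K^CB\ \text{ with an absolute exponent } C,
\qquad\text{and}\qquad K^\sharp\coloneqq\exp\big((\log K)^2\big).
\]
For a $K$-state, $\frac12\le|\det F|\le3$ on $\Sigma_{1/K}$.
By Cauchy's estimates $\tau$, $F^{\pm1}$, $d$, $a$, $H$ and their $y$-derivatives of any fixed order are $\lesssim1$ on $\Sigma_{1/(2K)}$.
The same holds after up to three time derivatives for $\tau,F^{\pm1},d$, and after one for $a,H$.

\subsection{The equations for a perturbation}

We perturb a state in the form
\begin{equation}\label{eq:pert}
X_+=X+\zeta,\qquad h_+=h+\eta,\qquad p_+=p+a\cdot\zeta+\tfrac12H\zeta\cdot\zeta+q ,
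\end{equation}
so that $q$ is a second order version of Alinhac's good unknown~\cite{Ali}.
Let $\nabla H[\zeta,\zeta]$ be the vector with components $(\partial_iH)\zeta\cdot\zeta$.
Since $\partial_ip=a\cdot\partial_iX$ and $\partial_ia=H\partial_iX$, we have the exact identity
\begin{equation}\label{eq:good}
\nabla p_+=F_+^\top(a+H\zeta)+\nabla q+\tfrac12\nabla H[\zeta,\zeta].
\end{equation}
Insert it into~\eqref{eq:res}, and use $\det F_+=1/h_++R_3^+$ as well as Piola's identity in the form $\det F_+=\det F+\nabla\cdot((\adj F)\zeta)+\det\nabla\zeta$.
This gives the new residuals
\begin{equation}\label{eq:newres}
R_1^+=L_1+N_1+R_3^+(a+H\zeta),\qquad R_2^+=L_2+N_2,\qquad R_3^+=L_3+N_3,
\end{equation}
with the linear parts
\begin{equation}\label{eq:L}
\begin{aligned}
L_1&=\zeta_{tt}+\tau H\zeta-\tau^2\eta a+(\cof F)\nabla q,\\
L_2&=\tfrac13\eta_{tt}+2p\tau^3\eta-\tau^2a\cdot\zeta-\tau^2q,\\
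L_3&=\nabla\cdot((\adj F)\zeta)+\tau^2\eta,
\end{aligned}
\end{equation}
and the remainders
\begin{equation}\label{eq:N}
\begin{aligned}
N_1&=R_1-R_3a+(\cof\nabla\zeta)\nabla q+\tfrac12(\cof F_+)\nabla H[\zeta,\zeta]+O_2,\\
N_2&=R_2+O_2,\qquad\qquad N_3=R_3+\det\nabla\zeta+O_2 .
\end{aligned}
\end{equation}
Here $O_2$ stands for the terms of degree at least two in $(\zeta,\eta,q)$ in the expansions of $(a+H\zeta)/h_+$, $-p_+/h_+^2$ and $-1/h_+$, respectively.
They contain no derivatives of the unknowns.

\section{The linearized problem}

Fix a $K$-state.
We construct right inverses of $L=(L_1,L_2,L_3)$ with bounds that are polynomial in $K$, first for slowly varying data and then for oscillating data.

\subsection{Slowly varying perturbations}\label{sec:slow}

Solutions of the initial value problem for $L$ may grow exponentially fast.
Following~\cite{OAI} we therefore solve a boundary value problem in time, and we pose it on the kernel of the constraint $L_3$.
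Let $\Hdiv=\{V\in L^2(\R^2)^2\colon\nabla\cdot V\in L^2(\R^2)\}$.

\begin{defi}[Admissible perturbations]
For $t\in[-T,T]$ we set
\[
\mathbb A(t)\coloneqq\{(\zeta,\eta)\in L^2(\R^2)^3\colon\ \nabla\cdot((\adj F)\zeta)+\tau^2\eta=0\}.
\]
\end{defi}

The next lemma is the Lagrangian counterpart of~\cite[Proposition~2]{NPT}.

\begin{lem}[Admissible perturbations and pressures]\label{lem:adm}
The map $\cA V\coloneqq(FV/\det F,\,-h^2\nabla\cdot V)$ is an isomorphism from $\Hdiv$ onto $\mathbb A(t)$.
If $\Psi=(\Psi_1,\Psi_2)\in L^2(\R^2)^2\times L^2(\R^2)$ satisfies $\int\Psi\cdot\cA V\,\mathrm dy=0$ for all $V\in\Hdiv$, then $q\coloneqq h^2\Psi_2$ belongs to $H^1$ and $\Psi=(-(\cof F)\nabla q,\tau^2q)$.
\end{lem}

\begin{proof}
The inverse of $\cA$ is given by $V=(\adj F)\zeta$, for which $\nabla\cdot V=-\tau^2\eta$.
The hypothesis on $\Psi$ reads $\int q\,\nabla\cdot V=\int V\cdot F^\top\Psi_1/\det F$.
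This says that $\nabla q=-F^\top\Psi_1/\det F$.
\end{proof}

\begin{prop}[Right inverse]\label{prop:slow}
There are an absolute constant $C_0$ and a linear map $f=(f_1,f_2,f_3)\mapsto(\zeta,\eta,q)$, preserving reality and evenness in time, such that $L(\zeta,\eta,q)=f$ and
\[
\|\zeta\|_{3,\rho'}+\|\eta\|_{3,\rho'}+\|q\|_{1,\rho'}\lesssim\frac{\|f_1\|_{1,\rho}+\|f_2\|_{1,\rho}+\|f_3\|_{3,\rho}}{\rho-\rho'}
\qquad\text{for }0<\rho'<\rho\le K^{-C_0}.
\]
\end{prop}

\begin{proof}
Subtracting $h^2f_3$ from $\eta$, we may assume that $f_3=0$.
Let $E=\mathrm{diag}(1,1,\frac13)$, and let $\mathcal V$ be the symmetric matrix such that $(L_1,L_2)=E(\zeta,\eta)_{tt}+\mathcal V(\zeta,\eta)$ for $q=0$.
We look for $V\in\mathcal H\coloneqq H^1_0(-T,T;\Hdiv)$ with
\begin{equation}\label{eq:var}
\mathcal B(V,\Phi)\coloneqq\iint E(\cA V)_t\cdot(\cA\Phi)_t-\mathcal V\cA V\cdot\cA\Phi=-\iint(f_1,f_2)\cdot\cA\Phi
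\qquad\text{for all }\Phi\in\mathcal H.
\end{equation}
By Definition~\ref{def:state}.iii), for real $(\zeta,\eta)=\cA V$ we have
\[
\mathcal V(\zeta,\eta)\cdot(\zeta,\eta)=\tau H\zeta\cdot\zeta-2\tau^2\eta\,a\cdot\zeta+2p\tau^3\eta^2\le3|\zeta|^2+18\eta^2 .
\]
The constant in Poincar\'e's inequality on $(-T,T)$ is $(2T/\pi)^2<1/200$.
Hence
\[
\mathcal B(V,V)\ge\tfrac15\iint|\zeta_t|^2+\eta_t^2\ge K^{-C}\|V\|_{\mathcal H}^2,
\]
and the Lax--Milgram lemma yields a unique solution.
By uniqueness it is real and even if $f$ is.

In the sense of distributions, \eqref{eq:var} means $\cA^\top\big(E(\cA V)_{tt}+\mathcal V\cA V-(f_1,f_2)\big)=0$.
The operator $\cA^\top E\cA$ from $\Hdiv$ to its dual is coercive with constant $K^{-C}$.
We may therefore solve for $V_{tt}$ and obtain a linear differential equation in $\Hdiv$ whose coefficients are $\lesssim1$ in $C^1$.
Thus $\|V\|_{C^3(\Hdiv)}\lesssim\|f\|_{C^1(L^2)}$.
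Lemma~\ref{lem:adm} now provides $q\in C^1(L^2)$, with the same bound, such that $L_1=f_1$ and $L_2=f_2$.

Finally, translate the coefficients and the data by $y_0\in\Sigma_\rho$.
Compared with the translation by $\re y_0$, this changes $\mathcal B$ and $\cA^\top E\cA$ by $\lesssim\rho$.
For large $C_0$ the real parts of the associated sesquilinear forms remain coercive, so all bounds persist.
The solution $V^{y_0}$ is holomorphic in $y_0$, and by uniqueness $V^{y_0+y_1}=V^{y_0}(\cdot+y_1)$ for real $y_1$.
Hence $(\zeta,\eta,q)$ extends holomorphically to $\Sigma_\rho$, with the above $L^2$ bounds on every translate of $\R^2$.
The mean value inequality gives the pointwise bounds on $\Sigma_{\rho'}$ at the cost of a factor $C/(\rho-\rho')$.
\end{proof}

\subsection{Oscillating perturbations}\label{sec:osc}

Let $n\in\R^2$ with $K^{-1}\le|n|\le K$ be the direction of the wave crests in label space, and set
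\[
m\coloneqq n^\perp,\qquad v\coloneqq Fn,\qquad\xi\coloneqq F^{-\top}m=v^\perp/\det F .
\]
In this subsection all coefficients are evaluated at $y=0$, and a prime denotes $\partial_t$.
A perturbation concentrated near $y=0$ that oscillates rapidly in $m\cdot y$ has a displacement $zv$, a depth amplitude $\eta$ and a pressure amplitude $\lambda$.
At leading order these scalars are governed by
\begin{equation}\label{eq:amp}
(zv)''+\tau zHv-\tau^2\eta a+\lambda v^\perp=f_1,\qquad
\tfrac13\eta''+2p\tau^3\eta-\tau^2z\,a\cdot v=f_2 .
\end{equation}
The component of the first equation along $v^\perp$ only defines $\lambda$.
Let $(z^\circ,\eta^\circ,\lambda^\circ)$ be the solution for $f=0$ with $|v|z=1$ and $z'=\eta=\eta'=0$ at $t=0$.
It is even in $t$, and we set $w\coloneqq|v|z^\circ$.
A nonzero real multiple of this solution is called a \emph{wave} with direction $n$.

\begin{lem}[Amplitude equations]\label{lem:amp}
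\leavevmode
\begin{enumerate}[label=\roman*)]
\item On $[0,T]$ we have $w>0$, $w'/w\ge-1$ and $|\eta^\circ|\le w$.
In particular $w(t_1)\le2w(t_2)$ for $0\le t_1\le t_2$.
\item The functions $z^\circ,\eta^\circ$ with three derivatives, and $\lambda^\circ$ with one, are pointwise $\lesssim w$.
The same holds for the solution of~\eqref{eq:amp} with zero data at $t=0$, if $f$ is even and $|f|+|f'|\le w$.
\item For a wave set $\alpha\coloneqq\eta-z\,n\cdot\nabla h$.
There is a vector $\mathfrak r$ with $|\mathfrak r|\lesssim\Res(S)$ such that
\begin{equation}\label{eq:ident}
(|v|^2z')'=(\tau^2\alpha a-z\mathfrak r)\cdot v,\qquad
\lambda|v|^2=(\tau^2\alpha a-z\mathfrak r)\cdot v^\perp-2z'\,v\times v' .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
With $\hat v=v/|v|$, $Q=|\hat v'|^2-\tau H\hat v\cdot\hat v$ and $\beta=\tau^2a\cdot\hat v$, the equations give
\[
w''=Qw+\beta\eta^\circ,\qquad(\eta^\circ)''=-6p\tau^3\eta^\circ+3\beta w .
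\]
Here $Q\ge-1$, $|\beta|\le2$, $|6p\tau^3|\le48$ and $w'(0)=0$.
Suppose that $w>0$ and $w'/w\ge-1$ on $[0,t]$.
Then $\sup_{[0,t]}|\eta^\circ|\le\frac1{200}\big(48\sup_{[0,t]}|\eta^\circ|+12w(t)\big)$, and so $|\eta^\circ|\le w$.
Therefore $(w'/w)'\ge-3-(w'/w)^2$, which improves the lower bound to $w'/w\ge-2/5$.
A continuity argument proves i).

Since $(w'/w)'\le Q+2\lesssim1$, we also have $|w'|\lesssim w$, and the equations give the first part of ii).
For the inhomogeneous problem write $|v|z=w\phi$.
Then
\[
(w^2\phi')'=w\big(\beta(\eta-\phi\eta^\circ)+f_1\cdot\hat v\big),\qquad
\eta''=-6p\tau^3\eta+3\beta w\phi+3f_2 .
\]
By i), the function $g=|\phi|+|\eta|/w$ satisfies $g(t)\le C\int_0^t(g+1)$, and hence it is bounded.
The derivatives are estimated by integrating these equations once, and by differentiating them once.

For iii), differentiate $R_1=X_{tt}+(\tau+R_3)a$ in the direction $n$.
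This gives
\[
v''+\tau Hv=\tau^2(n\cdot\nabla h)a+\mathfrak r,\qquad \mathfrak r\coloneqq n\cdot\nabla R_1-R_3Hv-(n\cdot\nabla R_3)a .
\]
The first equation in~\eqref{eq:amp} becomes $z''v+2z'v'+\lambda v^\perp=\tau^2\alpha a-z\mathfrak r$.
Its products with $v$ and $v^\perp$ are~\eqref{eq:ident}.
\end{proof}

\section{Adding a localized wave}\label{sec:packet}

We now show that any wave whose pressure amplitude is essentially nonpositive can be added to a state.
The same operation removes most of the old residual.
The size of the wave at time $t$ is measured by the weight
\[
\omega(t)\coloneqq w(t)/w(T)\le2 .
\]

\begin{prop}[Adding a wave]\label{prop:packet}
There are absolute constants $n_0$ and $C_*$ with the following property.
Let $S$ be a $K$-state, let $K^{C_*}\le k\le K^\sharp$, and assume that $\Res(S)\le k^{-2}$.
Let $(z,\eta,\lambda)$ be a wave with direction $n$, $K^{-1}\le|n|\le K$, such that
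\begin{equation}\label{eq:sign}
|z|+|\lambda||v|^2\le K\qquad\text{and}\qquad\lambda|v|^2\le K^{-1}\qquad\text{on }[0,T].
\end{equation}
Then there is a $k^2$-state $S_+$ on $[-T,T]$ with $\Res(S_+)\le e^{-K}$ and the following properties.
\begin{enumerate}[label=\roman*)]
\item $\|X_+-X\|_{3,k^{-2}}+\|h_+-h\|_{3,k^{-2}}+\|p_+-p\|_{1,k^{-2}}\le k^{-1/2}$.
\item At $y=0$, up to errors of size at most $K^{-1}$,
\begin{gather*}
h_+=h,\qquad a_+=a,\qquad\nabla h_+=\nabla h+\eta m,\qquad
\partial_t^iF_+=\partial_t^i(F+zv\otimes m)\quad(i=0,1),\\
d_+=d+\alpha\xi,\qquad M_+=M+z'\,v\otimes\xi .
\end{gather*}
\item For every $j\ge0$ and every $t$, the $H^j(\R^2)$ norms of $X_+-X$ and $h_+-h$ with three time derivatives, and of $p_+-p$ with one, are at most
$C_j\big(K^{n_0j}k^{-1}+k^{2j}\omega(t)\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\eps=1/k$, $\delta=K^{-2}$ and $\ell=K^{-n_0}$.
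The exponents hidden in $\lesssim$ will not depend on $n_0$ or $C_*$.
We choose first $n_0$ and then $C_*$ large.
In this proof the given wave is denoted by $(z^0,\eta^0,\lambda^0)$.
\smallskip

(I) \emph{Profiles.}
A profile is a function $U(t,y,\theta)$, even in $t$ and $2\pi$-periodic in $\theta$, which will be evaluated at $\theta=k\,m\cdot y$.
The gradient acts on profiles as $D=\nabla+km\,\partial_\theta$, and \eqref{eq:good}--\eqref{eq:N} hold for profiles with $D$ in place of $\nabla$.
Let $\overline U$ be the mean in $\theta$ and $\widetilde U=U-\overline U$ the oscillating part.
For $1\le\rho\le2$ we define
\[
|U|_{j,\rho}\coloneqq\|\overline U\|_{j,\rho\ell}+\sum_{i\le j}\sup\frac{e^{\rho|\re y|^2/\ell^2}}{\omega(t)}\,|\partial_t^i\widetilde U| ,
\]
where $U$ is holomorphic on $|\im y|<\rho\ell$, $|\im\theta|<\rho\delta$, and the supremum is taken over this set and $|t|\le T$.
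Since $\omega\le2$, these are algebra norms up to a constant.
For $1\le\rho-\Delta<\rho$, Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
\ell|\nabla U|_{j,\rho-\Delta}+\delta|\partial_\theta U|_{j,\rho-\Delta}\le C\Delta^{-1}|U|_{j,\rho}.
\end{equation}
Moreover $|y|e^{-\Delta|\re y|^2/\ell^2}\le C\ell/\Delta$ on $\Sigma_{2\ell}$.
So, for a coefficient $g$ with $|\nabla g|+|\nabla g_t|\lesssim1$ on $\Sigma_{2\ell}$,
\begin{equation}\label{eq:freeze}
\big|\big(g(t,y)-g(t,0)\big)\widetilde U\big|_{1,\rho-\Delta}\lesssim\ell\Delta^{-1}|\widetilde U|_{1,\rho}.
\end{equation}

We make the ansatz
\begin{equation}\label{eq:ansatz}
\zeta=\eps ZFn+\eps^{7/4}W\frac{Fm}{\det F}+\eps^{3/2}\zeta_\circ,\qquad
\eta=\eps Y+\eps^{3/2}\eta_\circ,\qquad
q=\eps^2\partial_\theta^{-1}P+\eps^{3/2}q_\circ .
\end{equation}
Here $Z,W,Y,P$ and $\partial_\theta^{-1}P$ have zero mean, and $\zeta_\circ,\eta_\circ,q_\circ$ do not depend on $\theta$.
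From now on $U$ is the collection of these seven unknowns.
Its norm $|U|_\rho$ uses $j=1$ for $P,q_\circ$ and $j=3$ for the others.
The first two equations are measured with $j=1$ and the third with $j=3$.

Consider the equations $L_i+N_i=0$.
Divide their oscillating parts by $\eps$, $\eps$ and $\eps^{3/4}$, respectively, and their means by $\eps^{3/2}$.
The result has the form $\cL U+\cN(U)=0$, where $\cL U$ consists of
\begin{itemize}
\item the left-hand sides of~\eqref{eq:amp}, with coefficients frozen at $y=0$, applied to $(Z,Y,P)$;
\item the term $|m|^2\partial_\theta W$;
\item the expressions $L(\zeta_\circ,\eta_\circ,q_\circ)$.
\end{itemize}
We obtain a right inverse $\cL^{-1}$ by applying Lemma~\ref{lem:amp}.ii) pointwise in $(y,\theta)$, by integration in $\theta$, and by Proposition~\ref{prop:slow}.
On the oscillating parts its norm is $\lesssim1$, without any power of $\ell$.
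On the means it is $\lesssim(\ell\Delta)^{-1}$ from the index $\rho$ to $\rho-\Delta$.

The leading term $U^0$ is given by $(Z,Y,P)=\chi(y)\psi(\theta)(z^0,\eta^0,\lambda^0)$, with the other components zero and
\[
\chi(y)=e^{-2y\cdot y/\ell^2},\qquad\psi(\theta)=(e^{4\delta}-1)\sum_{j\ge1}e^{-4\delta j}\,\frac{\sin j\theta}j .
\]
The function $\psi$ is bounded for $|\im\theta|<2\delta$.
By positivity of the Poisson kernel,
\begin{equation}\label{eq:skew}
-C\delta\le\psi'\le1=\psi'(0)\qquad\text{on }\R .
\end{equation}
We have $\cL U^0=0$, and $\varrho\coloneqq|U^0|_2+1\lesssim1$ by Lemma~\ref{lem:amp}.ii) and~\eqref{eq:sign}.
\smallskip

(II) \emph{The remainder.}
We claim that
\begin{equation}\label{eq:claim}
|\cL^{-1}\cN(U)|_{\rho-\Delta}\lesssim\Delta^{-C}\big(\ell+\eps^{1/4}\ell^{-C}\big)\qquad\text{if }|U|_\rho\le2\varrho .
\end{equation}
The errors made by freezing the coefficients have zero mean and contain no derivative in $y$ or $\theta$.
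By~\eqref{eq:freeze} they contribute the term $\ell$.
For the other terms, write $O(\eps^j)$ for a profile whose norm with index $\rho-\Delta/2$ is $\lesssim(\ell\Delta)^{-C}\eps^j$.
Before the division, it suffices to check two things.
All means must be $O(\eps^{7/4})$.
The oscillating parts must be $O(\eps^{5/4})$ in the first two equations and $O(\eps)$ in the third.

The remaining linear terms have zero mean.
In $L_1$ and $L_2$ they are $O(\eps^{7/4})$.
In $L_3$ they are $O(\eps)$, because $m\cdot n=0$ removes the only term of larger order.
Since $\Res(S)\le\eps^2$ and $D\zeta=O(1)$, all terms in~\eqref{eq:N} are $O(\eps^2)$, except for $(\cof D\zeta)Dq$ and $\det D\zeta$.
Up to signs, their components are $Dq\times D\zeta_i$ and $D\zeta_1\times D\zeta_2$.
For any two profiles,
\[
Df\times Dg=\nabla f\times\nabla g+k\,(\partial_\theta g\;n\cdot\nabla f-\partial_\theta f\;n\cdot\nabla g).
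\]
Hence $Dq\times D\zeta_i=k\eps^{3/2}\,\partial_\theta\zeta_i\;n\cdot\nabla q_\circ+O(\eps^2)$, and the first term is $O(\eps^{3/2})$ with zero mean.
Likewise $\det D\zeta=O(\eps)$, and after an integration by parts in $\theta$ its mean is
\[
k\,n\cdot\nabla\,\overline{\zeta_1\partial_\theta\zeta_2}+O(\eps^2).
\]
Since $\overline{Z\partial_\theta Z}=0$, we have $\overline{\zeta_1\partial_\theta\zeta_2}=O(\eps^{11/4})$.
So this mean is $O(\eps^{7/4})$, which proves~\eqref{eq:claim}.

The estimate holds for complex $U$, and $\cN$ is holomorphic in $U$.
Therefore the same bound holds for the Lipschitz constant of $\cL^{-1}\cN$ on $|U|_\rho\le\varrho$.
\smallskip

(III) \emph{Iteration.}
Let $I=\lceil K\rceil$ and $\Delta=1/(4I)$.
If $C_*$ is large in terms of $n_0$, the right-hand side of~\eqref{eq:claim} is $\lesssim\ell$.
Define $U^{i+1}=U^0-\cL^{-1}\cN(U^i)$.
For large $n_0$, induction gives
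\[
|U^i-U^0|_{2-i\Delta}\lesssim\ell,\qquad|U^i-U^{i-1}|_{2-i\Delta}\le K^{-i}\qquad(1\le i\le I).
\]
We take $U=U^I$ and define $S_+$ by~\eqref{eq:pert} and~\eqref{eq:ansatz} with $\theta=k\,m\cdot y$.
It is real and even in $t$.
The defect $\cL U+\cN(U)=\cN(U^I)-\cN(U^{I-1})$ is $\lesssim\ell^{-C}K^{-K}$ in the norms with index $3/2$.
By~\eqref{eq:newres}, so are the profiles $R_i^+$.

On $\Sigma_{k^{-2}}$ we have $|\im(k\,m\cdot y)|<\delta$.
Hence the norm $\|\cdot\|_{j,k^{-2}}$ of an evaluated profile is at most $C|\cdot|_{j,1}$.
This gives $\Res(S_+)\le e^{-K}$ and i).
The means of the increments are $\lesssim\eps^{3/2}$ on $\Sigma_\ell$.
Their evaluated oscillating parts are $\lesssim\eps\,\omega(t)$ on $\Sigma_{k^{-2}}$.
Cauchy's estimates on these two strips give iii).
\smallskip

(IV) \emph{The pressure Hessian.}
Now $O(\eps^j)$ denotes a quantity that is $\lesssim\ell^{-C}\eps^j$ pointwise on the complex domain with some index $\rho>1$.
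By Cauchy's estimates, applying $D$ to it costs one power of $\eps$.

We have $\det F_+=1/h_++R_3^+=\det F+O(\eps)$.
Also $(\cof F_+)m=(Fn+n\cdot D\zeta)^\perp$, and $n\cdot D=n\cdot\nabla$ contains no factor $k$.
Therefore $F_+^{-\top}m=\xi+O(\eps)$.
As $Dq=\eps Pm+O(\eps^{3/2})$, identity~\eqref{eq:good} yields
\begin{equation}\label{eq:aplus}
a_+=a+H\zeta+\eps P\xi+O(\eps^{3/2}).
\end{equation}
Since $D(a+H\zeta)=HF_++O(\eps)$, it follows that
\[
H_+=(Da_+)F_+^{-1}=H+\partial_\theta P\;\xi\otimes\xi+O(\eps^{1/2}).
\]
Recall that $|U-U^0|_{7/4}\lesssim\ell$, $\delta^{-1}\lesssim1$ and $\chi(y)|\xi(t,y)-\xi(t,0)|\lesssim\ell$.
At real points we obtain
\[
\big|H_+-H-\lambda^0\chi\psi'\;\xi(t,0)\otimes\xi(t,0)\big|\lesssim\ell .
\]
By~\eqref{eq:sign} and~\eqref{eq:skew}, $\lambda^0\psi'|\xi(t,0)|^2\le C\max(K^{-1},K\delta)=C/K$.
Thus $\Lambda_+(H_+)\le\Lambda_+(H)+C/K$.
Together with i) and~\eqref{eq:aplus}, this shows that the quantities in Definition~\ref{def:state}.iii) deteriorate by at most $C/K\le K^{-1/2}-k^{-1}$.
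Hence $S_+$ is a $k^2$-state.

Finally, at $y=0$ we have $\theta=0$ and $\chi=\psi'=1$.
So \eqref{eq:ansatz} and~\eqref{eq:aplus} give the first line of ii), with errors $\lesssim\ell$.
The second line follows, with errors of the same type, because $F+z^0v\otimes m=F(\mathrm{Id}+z^0n\otimes m)$ has the inverse $(\mathrm{Id}-z^0n\otimes m)F^{-1}$.
For large $n_0$ all these errors are at most $K^{-1}$.
\end{proof}

\section{Unstable layers}\label{sec:layers}

When $d$ is large we have $\alpha\approx-z\,v\cdot d$.
By~\eqref{eq:ident}, waves then grow if $d$ points against $a$.
This is the Rayleigh--Taylor instability.
To exploit it we need the configuration to persist for many growth times.
Throughout this section all quantities are evaluated at $y=0$.

\begin{defi}[Layers]\label{def:layer}
A $K$-state $S$ on $[-T,T]$ \emph{carries a $\Gamma$-layer} on $[t_0,T]$ if
\[
t_0=T-\Gamma^{-9/10}\ge0,\qquad\Gamma\le K,\qquad\log K\le(\log\Gamma)^3,\qquad\Res(S)\le e^{-\Gamma},
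\]
and if, with $G\coloneqq\Gamma^2h(t_0)^2/|a(t_0)|$, one has on $[t_0,T]$
\[
|M|\le\Gamma^{1/2},\qquad|h-h(t_0)|+|a-a(t_0)|+\Big|\frac dG+\frac{a(t_0)}{|a(t_0)|}\Big|\le\Gamma^{-1/2}.
\]
\end{defi}

Thus $\Gamma$ is the growth rate of the instability, and the slope $G$ is comparable to $\Gamma^2$.

\subsection{Creating a layer}

By Proposition~\ref{prop:packet}.ii), a wave adds $\alpha\xi$ to the slope and a shear proportional to $z'$ to the velocity gradient.
A large wave therefore creates a layer near a double zero of $z'$.

\begin{lem}[Creation of a layer]\label{lem:create}
Let $n_1$ be a sufficiently large absolute constant.
Let $S$ be a $K$-state, $K^{-1}\le|n|\le K$ and $0\le t_*\le T-K^{-1}$.
Suppose that the waves with direction $n$ satisfy
\begin{equation}\label{eq:double}
z'=0,\qquad a\cdot v=0,\qquad|\alpha|\ge K^{-1}|z||v|\qquad\text{at }t=t_* .
\end{equation}
Set $\Gamma=K^{n_1}$ and $T_+=t_*+\Gamma^{-9/10}$, and select the wave with $\alpha\xi=-\Gamma^2h^2a/|a|^2$ at $t_*$.
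Assume that $\lambda|v|^2\le\Gamma^{-3}$ on $[0,t_*)$, and that $\Res(S)\le k^{-2}$ for some $k$ with $\Gamma^{3C_*}\le k\le(\Gamma^3)^\sharp$.

Then Proposition~\ref{prop:packet} applies on $[-T_+,T_+]$ with $\Gamma^3$ in place of $K$, and $S_+$ carries a $\Gamma$-layer on $[t_*,T_+]$.
\end{lem}

\begin{proof}
Here $\lesssim$ refers to powers of $K$ that do not depend on $n_1$.
The normalization is possible because $\xi$ is parallel to $a$ at $t_*$, and it gives $|z(t_*)|\lesssim\Gamma^2$.
By Lemma~\ref{lem:amp}, $w\le2w(t_*)$ on $[0,T_+]$.
Hence $z$, $\alpha$, $\lambda$ and their first derivatives are $\lesssim\Gamma^2$ there.

On $[t_*,T_+]$ we have $|a\cdot v|\lesssim\Gamma^{-9/10}$.
Integrating the first identity in~\eqref{eq:ident} from $t_*$ gives $|z'|\lesssim\Gamma^{2-9/5}=\Gamma^{1/5}$.
On the same interval $\alpha\xi$ and $\tau^2\alpha\,a\cdot v^\perp$ vary by $\lesssim\Gamma^{11/10}$, and the latter equals $-\Gamma^2\det F$ at $t_*$.
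The second identity in~\eqref{eq:ident} thus gives $\lambda<0$ on $[t_*,T_+]$.
This verifies~\eqref{eq:sign} with $\Gamma^3$ in place of $K$.

Since $|d|+|M|+|h'|+|a'|\lesssim1$, Proposition~\ref{prop:packet}.ii) shows that $|M_+|\lesssim\Gamma^{1/5}$ on $[t_*,T_+]$, and that the sum in Definition~\ref{def:layer} is $\lesssim\Gamma^{-9/10}$.
These bounds suffice for large $n_1$.
Finally, $\log k^2\le18(\log\Gamma)^2$ and $\Res(S_+)\le\exp(-\Gamma^3)$.
\end{proof}

\subsection{From one layer to the next}

A wave that grows in a layer has $z'\ne0$.
We shall produce the double zero~\eqref{eq:double} with two auxiliary waves.
The following lemma allows us to ignore what happened to a wave before the layer appeared.

\begin{lem}[Riccati equations]\label{lem:ric}
Let $P_*,Q_*,b_*$ be continuous on $(-\infty,0]$, with finite positive limits at $-\infty$, and let $b_*'=P_*-Q_*b_*^2$.
Consider a sequence of solutions of $b'=P-Qb^2$ on intervals $[-L,0]$ with $L\to\infty$ and $b(-L)\ge-o(1)$.
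Assume that $P,Q$ are uniformly bounded, and that $P-P_*$ and $Q-Q_*$ tend to zero uniformly on $[-L,-\epsilon]$ for every $\epsilon>0$.
Then $b-b_*\to0$ uniformly on $[-L/2,0]$.
\end{lem}

\begin{proof}
Fix $R>0$ such that $P_*,Q_*,b_*$ are bounded below by a positive constant on $(-\infty,-R]$.
Eventually $c-Cb^2\le b'\le C-cb^2$ on $[-L,-R]$.
By comparison, $b$ lies between two positive constants on $[-L+1,-R]$, however large $b(-L)$ may be.
On this interval $(b-b_*)'=-Q(b+b_*)(b-b_*)+o(1)$, which gives the convergence on $[-L/2,-R]$.
On $[-R,0]$ the coefficients converge in $L^1$, and we conclude by continuous dependence.
\end{proof}

\begin{prop}[Inductive step]\label{prop:step}
Let the $K$-state $S$ carry a $\Gamma$-layer on $[t_0,T]$, with $\Gamma$ sufficiently large.
Three applications of Proposition~\ref{prop:packet} yield a state $S_+$ that carries a $\Gamma_+$-layer on an interval $[t_*,T_+]\subset(t_0,T)$, where $\Gamma_+\ge\Gamma^2$.
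\begin{enumerate}[label=\roman*)]
\item In each application the parameter $K'$, the frequency $k$ and the weight $\omega$ satisfy
\[
K'\ge K^\sharp,\qquad k=(K')^\sharp,\qquad\log k\le(\log\Gamma)^C,\qquad\omega\le\exp(-\Gamma^{1/20})\ \text{ on }[0,t_0].
\]
\item At some time in $[t_0,t_*]$ one has $|(M_+)_{21}-(M_+)_{12}|\ge\Gamma_+$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S_0=S$, and let $S_j$ be obtained from $S_{j-1}$ by adding the $j$th wave.
For $j=1,2$ we take $K'=K_{j-1}^\sharp$, where $K_{j-1}$ is the parameter of the state $S_{j-1}$.
For $j=3$ we use Lemma~\ref{lem:create}, so that $\Gamma_+=K_2^{n_1}$ and $K'=\Gamma_+^3$.
In all cases $k=(K')^\sharp$.
All these numbers are at most $\exp((\log\Gamma)^C)$, while all residuals are at most $e^{-\Gamma}$.
Hence the conditions $\Res\le k^{-2}$ hold, and $\mathfrak r$ is negligible in~\eqref{eq:ident}.

Below, $O(\cdot)$ and $o(1)$ have their usual meaning as $\Gamma\to\infty$, uniformly in $S$.
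We set
\[
s=\Gamma^{-1/50},\qquad L=\Gamma^{1/10},\qquad\sigma=\Gamma(t-T)\in[-L,0],\qquad\varsigma=s\sigma,
\]
and a dot denotes $\partial_\sigma$.
Note that $\Gamma^{-2/5}=o(s^2)$ and $sL=\Gamma^{2/25}$.
Components $v=(v^{(1)},v^{(2)})$ refer to the positively oriented orthonormal basis whose second vector is $a(t_0)/|a(t_0)|$.
With $J=\det F_0(t_0)$ and a parameter $\gamma\in[\frac12,2]$, the three directions are
\[
n_j=F_0(t_0)^{-1}(1,c_j),\qquad c_1=1,\quad c_2=-s,\quad c_3=\gamma s .
\]
The bound on $M$ gives $F_0n_j=(1,c_j)+O(\Gamma^{-2/5})$ and $\dot F_0n_j=O(\Gamma^{-1/2})$.
Since $n_i^\perp\cdot n_j=(c_j-c_i)/J$, Proposition~\ref{prop:packet}.ii) shows that $v_j\coloneqq F_{j-1}n_j$ satisfies
\begin{equation}\label{eq:vj}
v_j=F_0n_j+\sum_{i<j}\frac{c_j-c_i}J\,z_iv_i+O(\Gamma^{-1}),
\end{equation}
and this relation may be differentiated once.

We shall see successively that $c\le|v_j|\le C$ on $[-L,0]$, and that for $i<j$ the amplitude $z_i$ is $O(1/s)$ and satisfies~\eqref{eq:early} below.
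Let us record what follows from this for the $j$th wave.
We have $|\eta_i|\le|z_i||v_i|$ for every wave, and $n_j\cdot\nabla h_0=F_0n_j\cdot d_0$.
So Definition~\ref{def:layer} and Proposition~\ref{prop:packet}.ii) give, in the state $S_{j-1}$,
\begin{equation}\label{eq:alpha}
\alpha_j=Gz_j\big(c_j+O(\Gamma^{-2/5})\big),\qquad G\tau^2a=\Gamma^2\big((0,1)+O(\Gamma^{-1/2})\big).
\end{equation}
For $b_j\coloneqq|v_j|^2\dot z_j/z_j$, which does not depend on the normalization of the wave, \eqref{eq:ident} becomes
\begin{align}
\dot b_j&=c_jv_j^{(2)}-\frac{b_j^2}{|v_j|^2}+O(\Gamma^{-2/5}),\label{eq:ric}\\
\lambda_j|v_j|^2&=\Gamma^2z_j\Big(c_jv_j^{(1)}-2b_j\frac{v_j\times\dot v_j}{|v_j|^2}+O(\Gamma^{-2/5})\Big).\label{eq:lam}
\end{align}
By Lemma~\ref{lem:amp}.i) and~\eqref{eq:vj}, the initial value satisfies $b_j(-L)\ge-C\Gamma^{-1/2}=-o(s)$.

For each wave we shall verify that
\begin{equation}\label{eq:two}
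\int_{-L/2}^0\frac{b_j}{|v_j|^2}\,\mathrm d\sigma\ge csL\qquad\text{and}\qquad\lambda_j\le0\quad\text{for }-L/2\le\sigma\le0 .
\end{equation}
The integral equals $\log\big(z_j(0)/z_j(-L/2)\big)$, with $z_j$ regarded as a function of $\sigma$.
By Lemma~\ref{lem:amp}.i), $w_j(t)\le Ce^{-csL}w_j(T)$ at all earlier times.
All normalizations and all powers of the parameters are at most $\exp((\log\Gamma)^C)$.
Hence Lemma~\ref{lem:amp}.ii) gives
\begin{equation}\label{eq:early}
\omega_j+|z_j|+|z_j'|+|\lambda_j||v_j|^2\le\exp(-2\Gamma^{1/20})\qquad\text{for }0\le t\le\tfrac12(t_0+T).
\end{equation}
Thus \eqref{eq:two} implies the sign condition in~\eqref{eq:sign} on all of $[0,T]$.
For $j=1,2$ the size condition in~\eqref{eq:sign} holds because $K_{j-1}^C/s\le K_{j-1}^\sharp$.
\smallskip

(I) \emph{The turning wave.}
Here $v_1=(1,1)+O(\Gamma^{-2/5})$ and $\dot v_1=O(\Gamma^{-1/2})$.
Lemma~\ref{lem:ric}, applied to~\eqref{eq:ric} with $P_*=1$ and $Q_*=\frac12$, gives $b_1=\sqrt2+o(1)$ on $[-L/2,0]$.
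We normalize the wave by writing $z_1=-Js\varphi_1$ with $\varphi_1=1$ at $\sigma=0$.
Then \eqref{eq:two} follows, using~\eqref{eq:lam}.
On $[-L,0]$ we obtain
\[
\varphi_1=e^{\sigma/\sqrt2}+o(1),\qquad0<\varphi_1\le Ce^{\sigma/4},\qquad\dot\varphi_1=O(1).
\]
In particular, as a function of $\varsigma$, $\varphi_1$ is bounded and tends to zero uniformly on $\varsigma\le-\epsilon$.
\smallskip

(II) \emph{The braking wave.}
By~\eqref{eq:vj},
\[
v_2=\big(1+O(s),\ s(\varphi_1-1)+O(s^2)\big),\qquad\dot v_2=O(s).
\]
As a function of $\varsigma\in[-sL,0]$, the quotient $b=b_2/s$ solves $\partial_\varsigma b=1-\varphi_1-b^2/|v_2|^2+o(1)$.
Lemma~\ref{lem:ric} gives $b_2=s(1+o(1))$ for $-L/2\le\sigma\le0$.
We normalize by $z_2=\frac{3J}{2s}\varphi_2$ with $\varphi_2=1$ at $\sigma=0$.
The bracket in~\eqref{eq:lam} is $-s+O(s^2)$ and $z_2>0$, so \eqref{eq:two} holds.
On $[-L,0]$ we obtain $\varphi_2=e^\varsigma+o(1)$ and $\dot\varphi_2=O(s)$.
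\smallskip

(III) \emph{The main wave.}
The state $S_2$ is now fixed and does not depend on $\gamma$.
With $r=\frac32(1+\gamma)\varphi_2$, formula~\eqref{eq:vj} gives
\begin{equation}\label{eq:v3}
v_3=\big(1+r+O(s),\ s(\gamma-r+(1+r)\varphi_1)+O(s^2)\big),\qquad\dot v_3=O(s).
\end{equation}
The limiting equation for $b_3/s$ is therefore
\[
\partial_\varsigma b_*=\gamma(\gamma-r_*)-\frac{b_*^2}{(1+r_*)^2},\qquad r_*=\tfrac32(1+\gamma)e^\varsigma .
\]
It has the solution
\[
b_*=\gamma(1+r_*)\,\frac{2\gamma+1-r_*}{2\gamma+1+r_*},\qquad b_*(-\infty)=\gamma .
\]
Indeed, with $A=2\gamma+1$ both sides of the equation equal $\gamma r_*(A^2-2A-2Ar_*-r_*^2)/(A+r_*)^2$.
Lemma~\ref{lem:ric} gives $b_3=s(b_*+o(1))$ for $-L/2\le\sigma\le0$.
By compactness this is uniform in $\gamma$.
The bracket in~\eqref{eq:lam} is $\gamma s(1+r)+O(s^2)>0$.
Hence \eqref{eq:two} holds for any normalization with $z_3<0$.

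Now restrict to $-2\le\sigma\le-\frac12$, where $\varsigma=o(1)$ and $r=\frac32(1+\gamma)+o(1)$.
At $\varsigma=0$ we have $2\gamma+1-r_*=(\gamma-1)/2$.
So on this whole interval
\[
b_3<0\quad\text{if }\gamma=\tfrac12,\qquad b_3>0\quad\text{if }\gamma=2 .
\]
By~\eqref{eq:alpha} and~\eqref{eq:v3}, $a\cdot v_3$ is a positive multiple of
\[
e^{\sigma/\sqrt2}-\frac{3+\gamma}{5+3\gamma}+o(1).
\]
The fraction lies in $[\frac5{11},\frac7{13}]$, whereas $e^{-\sqrt2}<\frac14$ and $e^{-\sqrt2/4}>\frac7{10}$.
So for every $\gamma$,
\[
a\cdot v_3<0\quad\text{if }\sigma=-2,\qquad a\cdot v_3>0\quad\text{if }\sigma=-\tfrac12 .
\]
Both $b_3$ and $a\cdot v_3$ are continuous on the rectangle $[\frac12,2]\times[-2,-\frac12]$.
By the Poincar\'e--Miranda theorem they have a common zero.
We fix this value of $\gamma$ and call the corresponding time $t_*$.

The first two conditions in~\eqref{eq:double} now hold exactly.
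The third follows from~\eqref{eq:alpha}, and $T-t_*\ge1/(2\Gamma)\ge1/K_2$.
The normalization in Lemma~\ref{lem:create} has $\alpha_3\,a\cdot v_3^\perp<0$ at $t_*$.
Since $a\cdot v_3^\perp>0$ and $\alpha_3/z_3>0$, this means $z_3<0$.
So \eqref{eq:two} and~\eqref{eq:early} give the required bound on $\lambda_3$, and Lemma~\ref{lem:create} yields $S_+=S_3$.
Replacing $T$ by $T_+$ changes $\omega_3$ by a bounded factor, since $b_3$ and $\dot v_3$ are bounded for $-2\le\sigma\le0$.
Together with~\eqref{eq:early} this proves i).

Finally, $|z_3(t_*)|\ge K_2^{-C}\Gamma_+^2$, while $|z_3(t_0)|\le1$.
Hence $|z_3'|\ge K_2^{-C}\Gamma_+^2$ somewhere on $[t_0,t_*]$.
The vectors $v_3$ and $\xi_3$ are orthogonal and have lengths of order one, and the velocity gradient of $S_2$ is at most $K_2^C$.
As $n_1$ is large, ii) follows from the formula for $M_+$ in Proposition~\ref{prop:packet}.
\end{proof}

\section{Wave breaking}\label{sec:main}

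It remains to create a first layer and to pass to the limit.
In the statement below all functions and derivatives are Eulerian.

\begin{thm}[Wave breaking from rest]\label{thm:main}
For every $\eps_0\in(0,\frac12)$ there exist a time $T_*\in(0,\eps_0)$ and a solution of the Green--Naghdi equations~\eqref{eq:GN} on $[0,T_*)\times\R^2$ with the following properties.
\begin{enumerate}[label=\roman*)]
\item One has $(h-1,u)\in C^\infty([0,T_*);H^j(\R^2))$ for every $j$, and $u(0,\cdot)=0$.
\item For all $t<T_*$,
\[
\|h(t)-1\|_{L^2\cap L^\infty}+\|u(t)\|_{L^2\cap L^\infty}+\|\nabla\cdot u(t)\|_{L^2\cap L^\infty}\le\eps_0 .
\]
\item There is a particle trajectory $x(t)$, which converges as $t\uparrow T_*$, such that
\[
\limsup_{t\uparrow T_*}|\nabla h(t,x(t))|=\limsup_{t\uparrow T_*}|\curl u(t,x(t))|=\infty .
\]
\end{enumerate}
In particular, for every $N\ge4$ the unique solution in $H^N\times\mathbb X^N$ with these data has lifespan $T_*$.
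\end{thm}

\begin{proof}
(I) \emph{A first state.}
Choose $\Phi\in C_c^\infty(\R^2)$ such that $\phi\coloneqq\partial_1\Phi$ equals $y_1+y_2^3$ near the origin.
For small $\kappa>0$ let $X^{\rm in}(y)=y-\kappa\big((1-\frac13\Delta)\Phi,0\big)$, where $\Delta$ is now the Laplacian.
Define an initial depth by $h^{\rm in}\circ X^{\rm in}=1/\det\nabla X^{\rm in}$, and take the initial velocity to be zero.
In every Sobolev space we have, using~\eqref{eq:ell} for the pressure,
\[
h^{\rm in}=1+\kappa(1-\tfrac13\Delta)\phi+O(\kappa^2),\qquad p^{\rm in}=\tfrac12+\kappa\phi+O(\kappa^2).
\]
Hence $d=\kappa(1,-2)+O(\kappa^2)$ and $a=\kappa(1,0)+O(\kappa^2)$ at $(t,y)=(0,0)$.
We fix $\kappa$ much smaller than $\eps_0$ and so small that these vectors are not parallel.
We set $a_*=\kappa/2$.

Let $N$ be a large absolute integer, and take the local solution in $H^N\times\mathbb X^N$ with these data.
By time reversal it extends to $[-T,T]$, with $h,p$ even and $u$ odd.
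Let $X$ be its flow with $X(0,\cdot)=X^{\rm in}$.
In the labels $y$ the residuals~\eqref{eq:res} vanish.
By~\eqref{eq:GN} and~\eqref{eq:ell}, the functions $X-y$, $h-1$ and $p-\frac12$ belong to $C^3([-T,T];H^{N-5})$, and they are even.
We decrease $T<\min(\eps_0,\frac1{10})$ so that these functions, as well as $X_t$ and $h_t$, are $O(\kappa)$ in $H^4$, and so that $|a(t,0)|\ge3\kappa/4$.

Now cut off the Fourier transforms of $X-y$, $h-1$ and $p-\frac12$ at frequency $K^{1/2}$, and call the result $S$.
As $K\to\infty$, the truncated functions and their residuals stay bounded on $\Sigma_{K^{-1/2}}$, and $|h-1|\le C\kappa$ there.
On $\R^2$ the residuals and their relevant time derivatives are $O(K^{-(N-9)/2})$ in $L^2\cap L^\infty$.
The three lines theorem gives $\Res(S)=O(K^{-(N-9)/4})$.
Thus, if $N$ and then $K$ are large, $S$ is a $K$-state with $\Res(S)\le k^{-2}$ for $k=K^{3n_1C_*}$.
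\smallskip

(II) \emph{The cascade.}
Choose $n$ such that $v=a^\perp/|a|$ at $(t,y)=(0,0)$.
At $t_*=0$ we have $z'=0$, $a\cdot v=0$ and $\alpha=-z\,v\cdot d$.
The number $|v\cdot d|$ is bounded below independently of $K$, so \eqref{eq:double} holds.
Lemma~\ref{lem:create} gives a state $S^1$ that carries a $\Gamma_1$-layer on $[t_1,T_1]$, where $t_1=0$ and $\Gamma_1=K^{n_1}$ is as large as we wish.

Repeated use of Proposition~\ref{prop:step} gives $K_\nu$-states $S^\nu$ that carry $\Gamma_\nu$-layers on intervals $[t_\nu,T_\nu]$, with $\Gamma_{\nu+1}\ge\Gamma_\nu^2$.
These intervals are strictly nested and shrink to a point $T_*\in(0,\eps_0)$.
From one application of Proposition~\ref{prop:packet} to the next, the parameter $K'$ is at least squared.
\smallskip

(III) \emph{The limit.}
Fix $\nu$ and $j$.
Consider any application made after the construction of $S^\nu$, and let $\Gamma$ be the growth rate of the layer in which it is made.
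By Propositions~\ref{prop:packet}.iii) and~\ref{prop:step}.i), on $[0,t_\nu]$ its increments are bounded in $H^j$ by
\[
C_j\Big(\frac{(K')^{n_0j}}{(K')^\sharp}+k^{2j}\exp(-\Gamma^{1/20})\Big)\le\frac{C_j'}{K'} ,
\]
where we used $K'\le k\le\exp((\log\Gamma)^C)$.
The sum of these bounds is at most $2C_j'/K_\nu^\sharp$.
Hence $X-y$ and $h-1$ converge in $C^3([0,t_\nu];H^j)$, and $p-\frac12$ converges in $C^1([0,t_\nu];H^j)$.
The residuals tend to zero.
The limit therefore solves $R_1=R_2=R_3=0$ on $[0,T_*)$, and $X_t(0,\cdot)=0$ by evenness.

For each $t<T_*$ the map $X(t,\cdot)$ is a bounded perturbation of the identity with Jacobian $1/h\ge2/3$.
It is thus a proper local diffeomorphism of $\R^2$, hence a diffeomorphism, and its inverse has bounded derivatives.
Composing $h$, $X_t$ and $p$ with the inverse gives a solution of~\eqref{eq:GN} that is continuous with values in every $H^j$.
Smoothness in time follows from~\eqref{eq:GN} and~\eqref{eq:ell}.
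This proves i).

By Proposition~\ref{prop:packet}.i), all increments of $h$, $X_t$ and $h_t$ add up to at most $1/K$ in $L^2\cap L^\infty$, uniformly on $[0,T_*)$.
In the labels, $u=X_t$ and $\nabla\cdot u=-h_t/h$.
So the sum in ii) is at most $C(\kappa+1/K)\le\eps_0$.

Let $x(t)=X(t,0)$.
It converges as $t\uparrow T_*$ because $u$ is bounded.
On $[0,t_\nu]$ the values of $d$ and $M$ at $y=0$ differ from those of $S^\nu$ by at most $K_\nu^C/K_\nu^\sharp\le1$.
By Definition~\ref{def:layer}, $|\nabla h(t_\nu,x(t_\nu))|\ge c\,\Gamma_\nu^2$.
By Proposition~\ref{prop:step}.ii), $|\curl u(t,x(t))|\ge\Gamma_\nu-2$ at some $t\in[t_{\nu-1},t_\nu]$.
This proves iii).
The last assertion follows from uniqueness and the embedding $H^4\subset W^{1,\infty}$.
\end{proof}

\begin{rmk}
Two features of the singularity deserve mention.
\begin{enumerate}[label=(\roman*)]
\item (Irrotational flows)
The generalized vorticity $\curl\big(u-\frac1{3h}\nabla(h^3\nabla\cdot u)\big)$ remains zero if it is zero initially~\cite[\S1.3]{DI}.
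Our solutions start from rest, so they belong to the class that corresponds to irrotational water waves.
In this class $\curl u$ need not vanish, and by Theorem~\ref{thm:main} it need not stay bounded.
\item (No compression)
A shock of the shallow water equations forms through unbounded compression.
Here $\nabla\cdot u$ stays small.
By Definition~\ref{def:state}.iii), the pressure gradient and hence the acceleration $D_tu$ also stay bounded.
\end{enumerate}
\end{rmk}

\section{Conclusion}

We have shown that the two-dimensional Green--Naghdi equations are not globally well-posed for smooth data, even if the depth never approaches zero.
Small amplitude, small energy and vanishing generalized vorticity do not restore global regularity.
In particular, no continuation criterion can rest only on positive lower and upper bounds for $h$ together with bounds for $u$ and $\nabla\cdot u$.

Several questions are not addressed by this construction.
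The initial surface has small amplitude but a large slope, so the theorem says nothing about data that are small in $C^1$.
The data are finely tuned, and we do not know whether breaking occurs for an open set of data.
The mechanism needs waves in different directions and has no one-dimensional analogue.
Finally, the singularity forms at scales far below the depth, where the model no longer approximates the water waves equations, and we draw no conclusion about the latter.

\begin{thebibliography}{99}\small

\bibitem{Ali} S.~Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.

\bibitem{AB} L.~Alp\"oge and T.~Buckmaster, Preprint on blow-up for the Boussinesq equations with smooth forcing, 2026.

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster and M.~P.~Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

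\bibitem{AL} B.~Alvarez-Samaniego and D.~Lannes, A Nash--Moser theorem for singular evolution equations. Application to the Serre and Green--Naghdi equations, \emph{Indiana Univ. Math. J.} 57 (2008), 97--131.

\bibitem{BG} H.~Bae and R.~Granero-Belinch\'on, Singularity formation for the Serre--Green--Naghdi equations and applications to $abcd$-Boussinesq systems, arXiv:2001.11937.

\bibitem{CLM1} D.~C\'ordoba, A.~La\'in-Sanclemente and L.~Mart\'inez-Zoroa, Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\epsilon}\cap L^2$ force, arXiv:2505.20988.

\bibitem{CLM2} D.~C\'ordoba, A.~La\'in-Sanclemente and L.~Mart\'inez-Zoroa, Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}$ force, arXiv:2605.29866.

\bibitem{CM} D.~C\'ordoba and L.~Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\varepsilon}\cap L^2$ force, preprint, 2023.

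\bibitem{DI} V.~Duch\^ene and S.~Israwi, Well-posedness of the Green--Naghdi and Boussinesq--Peregrine systems, arXiv:1611.04305.

\bibitem{DK} V.~Duch\^ene and C.~Klein, Numerical study of the Serre--Green--Naghdi equations and a fully dispersive counterpart, arXiv:2005.13234.

\bibitem{Inh} \emph{Finite-time blow-up of smooth solutions to the two-dimensional inhomogeneous incompressible Euler equations}, arXiv:2612.20340.

\bibitem{GN} A.~E.~Green and P.~M.~Naghdi, A derivation of equations for wave propagation in water of variable depth, \emph{J. Fluid Mech.} 78 (1976), 237--246.

\bibitem{Gue} B.~Guelmame, On the blow-up scenario for some modified Serre--Green--Naghdi equations, arXiv:2403.02208.

\bibitem{LPP} J.-G.~Liu, R.~L.~Pego and Y.~Pu, Well-posedness and derivative blow-up for a dispersionless regularized shallow water system, arXiv:1810.06096.

\bibitem{MS} J.~Miles and R.~Salmon, Weakly dispersive nonlinear gravity waves, \emph{J. Fluid Mech.} 157 (1985), 519--531.

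\bibitem{NPT} S.~Noelle, M.~Parisot and T.~Tscherpel, A class of boundary conditions for time-discrete Green--Naghdi equations with bathymetry, arXiv:2106.05048.

\bibitem{OAI} OpenAI, Preprint on finite-time blow-up for the unforced three-dimensional Euler equations, 2026.

\bibitem{Serre} F.~Serre, Contribution \`a l'\'etude des \'ecoulements permanents et variables dans les canaux, \emph{La Houille Blanche} 8 (1953), 374--388 and 830--872.

\bibitem{SWZ} F.~Shao, D.~Wei and Z.~Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.

\bibitem{Whitham} G.~B.~Whitham, \emph{Linear and Nonlinear Waves}, Wiley, New York, 1974.

\bibitem{Zheng} F.~Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.

\end{thebibliography}

\end{document}
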